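# The symbol criterion for invariant laws and a Markovian superposition principle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Behme and Schnurr proposed the identity $\int e^{ix\cdot\xi}p(x,\xi)\,\mu(dx)=0$ as a criterion for $\mu$ to be an invariant law of an Itô process with symbol $p$. We consider an arbitrary Borel symbol and assume only that these integrals exist. We prove that the identity holds if and only if some Markov semimartingale with symbol $p$, possibly time-inhomogeneous, has law $\mu$ at all times. More generally, we show that the process in the superposition principle for local and non-local Fokker–Planck equations can always be chosen Markov. No uniqueness, ellipticity, continuity or local boundedness is needed. The main tool is a selection theorem for the Chapman–Kolmogorov equation, which also gives Kellerer's theorem in every dimension for the simple Markov property.

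## 1. Introduction

### Setting

A *symbol* is a function

$$p(x,\xi)=-i\ell(x)\cdot\xi+\tfrac12\xi\cdot Q(x)\xi+\int\big(1-e^{iy\cdot\xi}+iy\cdot\xi\,1_{|y|\le1}\big)N(x,dy),\qquad x,\xi\in\mathbb R^d,$$

where $(\ell,Q,N)$ is a Borel family of Lévy triplets. Its *Lévy-type operator* acts on $f\in C_b^2$ by

$$Af(x)=\ell(x)\cdot\nabla f(x)+\tfrac12\operatorname{tr}\big(Q(x)\nabla^2f(x)\big)+\int\big(f(x+y)-f(x)-y\cdot\nabla f(x)1_{|y|\le1}\big)N(x,dy).$$

Thus $Ae_\xi=-p(\cdot,\xi)e_\xi$, where $e_\xi(x)=e^{ix\cdot\xi}$. We write $\mu(f)=\int f\,d\mu$.

A *process with symbol $p$* is a càdlàg $\mathbb R^d$-valued semimartingale with differential characteristics $(\ell,Q,N)(X_t)$. An *Itô process* in the sense of [4] is a time-homogeneous strong Markov family, with right-continuous filtration, that has this property under every $P^x$. In the cases treated in [4], $p$ is the probabilistic symbol used there.

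Throughout, *Markov* means the simple Markov property with respect to $\sigma(X_r:r\le s)$ at every time $s$. The transition kernels may depend on time.

The criterion of Behme and Schnurr for a probability measure $\mu$ is

$$\int e^{ix\cdot\xi}p(x,\xi)\,\mu(dx)=0. \tag{1}$$

### Previous results

**The criterion.** Behme and Schnurr [4] prove that an invariant law satisfies (1) in three situations:

- $C_c^\infty$ lies in the domain of the generator and the integrals exist (Theorem 3.1);
- the characteristics are bounded and finely continuous (Theorem 3.3);
- the process solves an SDE of one of three special types.

Their converse (Theorem 4.1) gives only *infinitesimal invariance*: $\mu(Af)=0$ for all $f\in C_c^\infty$. Behme and Oechsler [3] rewrite infinitesimal invariance as a distributional equation. Knopova, Mokanu and Schilling [14] study it for additive Lévy noise, assuming weak uniqueness and that $C_c^\infty$ is a core.

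**From the equation to a process.** Echeverría's theorem [9] and its extensions [6, 16] associate a stationary solution of the martingale problem with an infinitesimally invariant law. The time-dependent version is the Ambrosio–Figalli–Trevisan superposition principle [23]. For diffusions, Bogachev, Röckner and Shaposhnikov [7] prove it when $(|Q|+|\ell\cdot x|)/(1+|x|^2)$ is integrable. With jumps, Röckner, Xie and Zhang [21] prove it under uniform growth bounds and a logarithmic moment bound. Without a further hypothesis such as uniqueness, these results do not give a Markov process.

**The Markov property.** Markov processes with prescribed marginals have been obtained under additional hypotheses:

- restricted uniqueness, as in Beznea, Cîmpean and Röckner [5], who construct right processes under further regularity;
- hypotheses that allow entropy minimisation [1, 2];
- the continuity equation in dimension one (Boubel and Juillet [8]);
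- a regularity condition on the path law, or a vector field that is singular only at countably many times (Pitcho [19, 20]).

Krylov's Markov selection needs no uniqueness, but it does not preserve prescribed marginals. The basic obstacle is that the Markov property is lost under weak limits.

### New results

Put
$$q(x)=\sup\{|p(x,\xi)|:\ |\xi|\le(1+|x|)^{-1}\}.$$

**Theorem 1 (the criterion).** Let $p$ be any symbol and $\mu$ a probability measure on $\mathbb R^d$.

**(a)** If a process with symbol $p$ has law $\mu$ at all times, then (1) holds for every $\xi$ such that $p(\cdot,\xi)\in L^1(\mu)$.

**(b)** If $p(\cdot,\xi)\in L^1(\mu)$ for every $\xi$, the following are equivalent.

- (i) Identity (1) holds for all $\xi$.
- (ii) $\mu(Af)=0$ for all $f\in C_c^\infty$.
- (iii) Some process with symbol $p$ has law $\mu$ at all times.
- (iv) Some **Markov** process with symbol $p$ has law $\mu$ at all times.

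For any $h>0$, the process in (iv) can be chosen with transition kernels that are $h$-periodic in time.

**(c)** The conclusions of (b) hold under the weaker hypothesis $\mu(q)<\infty$ if (i) is replaced by

$$\lim_{R\to\infty}\int_{|x|\le R}e^{ix\cdot\xi}p(x,\xi)\,\mu(dx)=0\quad\text{in }\mathcal S'(\mathbb R^d_\xi). \tag{2}$$

Part (a) is elementary, but it removes all structural hypotheses from the necessity theorems of [4]. The implication (ii)⇒(iii) is of Echeverría type. The main new assertion is (ii)⇒(iv), which is a case of the next theorem.

**Theorem 2 (Markovian superposition principle).** Let $A_t$ be Lévy-type operators whose triplets are Borel in $(t,x)$. Let $(\mu_t)_{t\ge0}$ be a weakly continuous family of probability measures such that, for all $f\in C_c^\infty$ and $t\geq 0$,

$$\int_0^t\mu_r(|A_rf|)\,dr<\infty,\qquad \mu_t(f)=\mu_0(f)+\int_0^t\mu_r(A_rf)\,dr. \tag{3}$$

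Then there is a Markov process $X$, càdlàg in the one-point compactification of $\mathbb R^d$, such that $X_t\sim\mu_t$ for all $t$ and

$$M_t^f=f(X_t)-f(X_0)-\int_0^tA_rf(X_r)\,dr$$

is a martingale for every $f\in C_c^\infty$.

Suppose also that for each $T$ there are $\chi_n\in C_c^\infty$ with

$$0\le\chi_n\le1,\qquad \chi_n\to1\text{ pointwise},\qquad \int_0^T\mu_r(|A_r\chi_n|)\,dr\to0. \tag{4}$$

Then $X$ is a càdlàg $\mathbb R^d$-valued semimartingale with differential characteristics $(\ell_t,Q_t,N_t)(X_t)$.

Condition (4) holds whenever $\int_0^T\mu_t(q_t)\,dt<\infty$, by Lemma 5(d) below. So an integrated growth bound suffices, and no logarithmic moment is needed. For diffusions, (4) also holds under the condition of [7], as one sees with radial cut-offs.

The Markov property comes from the following abstract result. It assumes neither convexity nor any regularity in time.

**Theorem 3 (selection).** Let $I\subset\mathbb R$ be an interval and let $H_t$, $t\in I$, be separable real Hilbert spaces. For $s<t$, let $K_{s,t}$ be a nonempty set of linear contractions $H_t\to H_s$ that is compact in the weak operator topology. Suppose that

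$$K_{r,s}K_{s,t}\subset K_{r,t}\qquad(r<s<t).$$

Then there are $T_{s,t}\in K_{s,t}$ with $T_{r,s}T_{s,t}=T_{r,t}$ for all $r<s<t$.

**Limits of the result.** In Theorem 1(iv), "Markov process" cannot be replaced by "Itô process", even for bounded characteristics in dimension one (Example 7). We do not know whether a time-homogeneous simple Markov process always exists. We obtain only arbitrarily small periods.

**Sources of the methods.** The proof of Theorem 3 uses minimal compact families, as in the Ellis–Numakura lemma. It also uses points of weak-to-norm continuity, in the spirit of the Namioka–Asplund proof of the Ryll-Nardzewski theorem [17]. The convexity inequality in Section 4 comes from Echeverría's argument, and the duality there is in the spirit of [22, 11].

## 2. Proof of the selection theorem

Call a family $(K_{s,t})$ as in Theorem 3 a *system*. By compactness, the intersection of a chain of systems is a system. By Zorn's lemma we may therefore assume that $K$ is **minimal** under inclusion. We show that every $K_{s,t}$ is then a singleton, which proves the theorem.

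Topological terms for operators refer to the weak operator topology, in which multiplication is separately continuous. Put $K_{t,t}=\{\mathrm{id}\}$. Operators act coordinatewise on the Hilbert spaces $H_t^n$. For $x\in H_t^n$, the set $K_{s,t}x$ is weakly compact.

For a bounded set $C$, let $\kappa(C)$ be the infimum of those $\rho$ for which finitely many balls of radius $\rho$ cover $C$.

**Step 1. For $t_0<\dots<t_m$, the set $K_{t_0,t_1}\cdots K_{t_{m-1},t_m}$ is dense in $K_{t_0,t_m}$.**

Fix $t$. For all $s<t<u$, replace $K_{s,u}$ by $\overline{K_{s,t}K_{t,u}}$, and leave the other sets unchanged. By separate continuity, the result is a subsystem. By minimality it equals $K$. The general statement follows by induction, again using separate continuity.

**Step 2. Every $K_{s,t}$ contains a regular element.**

We call $U\in K_{s,t}$ *regular* if, for every $x\in H_t$, the map $V\mapsto Vx$ from $K_{s,t}$ to $(H_s,\|\cdot\|)$ is continuous at $U$. The same then holds for $x\in H_t^n$.

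Let $(e_j)$ be dense in $H_t$. The functions $V\mapsto\|Ve_j\|$ are bounded and lower semicontinuous on a compact Hausdorff space. By Baire's theorem they have a common point of continuity $U$. In a Hilbert space, weak convergence together with convergence of norms implies norm convergence. Hence $V\mapsto Ve_j$ is norm continuous at $U$ for all $j$. Since all the operators are contractions, $U$ is regular.

**Step 3. For $x\in H_t^n$, we have $\kappa(K_{r,t}x)\to0$ as $r\uparrow t$.**

For $r<t$, put $\psi(r)=\min\{\|Vx\|:V\in K_{r,t}\}$. This function is nondecreasing, because the operators are contractions. Let $m=\sup_{r<t}\psi(r)$.

For every $r<t$, replace $K_{r,t}$ by the nonempty compact set $\{V\in K_{r,t}:\|Vx\|\le m\}$, and leave the other sets unchanged. This is a subsystem. By minimality,

$$\psi(r)\le\|y\|\le m\qquad\text{for all }y\in C:=K_{r,t}x.$$

Let $\delta>0$. For $z\in C$, the set $\{y\in C:\langle y,z\rangle>\|z\|^2-\delta\}$ is a weak neighbourhood of $z$ in $C$. Its points satisfy

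$$\|y-z\|^2\le m^2-\psi(r)^2+2\delta.$$

Finitely many such neighbourhoods cover $C$. Therefore $\kappa(C)^2\le m^2-\psi(r)^2$, which tends to zero as $r\uparrow t$.

**Step 4. Tracks and their existence.**

Let $s<u$. Consider a partition of $(s,u]$ into finitely or infinitely many intervals of the form $(t',t]$. Let $P$ consist of $s$ and all the right endpoints. Then $P$ is countable and contains $u$ and all the left endpoints.

The set $P$ contains no strictly increasing sequence. Indeed, the limit of such a sequence would lie in some $(t',t]$, whose interior does not meet $P$. We may therefore use transfinite induction *downwards* along $P$. Each point of $P\setminus\{u\}$ is either a left endpoint or a limit from the right of points of $P$.

An *$\varepsilon$-track on $[s,u]$* is such a partition together with vectors $x_t\in H_t^n$, $t\in P$, such that:

- **(T1)** $x_a\in K_{a,b}x_b$ for all $a<b$ in $P$;
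- **(T2)** for each interval $(t',t]$, we have $x_{t'}=U_tx_t$ for a regular $U_t\in K_{t',t}$;
- **(T3)** for each interval $(t',t]$ and each $r\in(t',t)$, we have $\kappa(K_{r,t}x_t)\le\varepsilon$.

We say that the track leads from $x_u$ to $x_s$. Two $\varepsilon$-tracks on adjacent intervals that agree at the common endpoint concatenate to an $\varepsilon$-track.

*For every $x\in H_u^n$ and $\varepsilon>0$, there is an $\varepsilon$-track on $[s,u]$ starting from $x$.* We construct it by transfinite recursion, starting with $x_u=x$.

If we have reached $t>s$, use Step 3 to choose $t'\in[s,t)$ satisfying (T3). Then choose a regular $U_t\in K_{t',t}$ and put $x_{t'}=U_tx_t$.

At a limit stage, let $t$ be the infimum of the times $b$ already reached. By (T1), the nonempty weakly compact sets $K_{t,b}x_b$ decrease as $b\downarrow t$. Choose $x_t$ in their intersection.

Both operations preserve (T1). The times decrease strictly, so the recursion reaches $s$ at a countable ordinal. The intervals obtained cover $(s,u]$, because the first stage with time below a given $r\in(s,u]$ is a successor stage.

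**Step 5. For all $x\in H_u^n$ and $\varepsilon>0$, the following set is dense in $K_{s,u}$:**

$$G_{s,u}(x,\varepsilon)=\{V\in K_{s,u}:\text{ some }\varepsilon\text{-track on }[s,u]\text{ leads from }x\text{ to }Vx\}.$$

These sets are nonempty by Step 4 and (T1). Deleting coordinates from an $\varepsilon$-track gives an $\varepsilon$-track. Hence

$$G_{s,u}\big((x,y),\min(\varepsilon,\varepsilon')\big)\subset G_{s,u}(x,\varepsilon)\cap G_{s,u}(y,\varepsilon').$$

It follows that

$$K'_{s,u}=\bigcap_{n\ge1,\ x\in H_u^n,\ \varepsilon>0}\overline{G_{s,u}(x,\varepsilon)}$$

is nonempty and compact.

We check that $K'$ is a system. Let $U\in K'_{r,s}$ and $V\in K'_{s,u}$. Fix $x$, $\varepsilon$ and an open neighbourhood $W$ of $UV$. First choose $V_1\in G_{s,u}(x,\varepsilon)$ with $UV_1\in W$. Then choose $U_1\in G_{r,s}(V_1x,\varepsilon)$ with $U_1V_1\in W$. Each choice uses only separate continuity. Concatenating the tracks gives $U_1V_1\in G_{r,u}(x,\varepsilon)$. Thus $UV\in K'_{r,u}$.

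By minimality $K'=K$, as claimed.

**Step 6. Refinement of tracks.**

*Let $(x_t)_{t\in P}$ be a track on $[s,u]$ and let $\varepsilon,\delta>0$. There is an $\varepsilon$-track $(y_t)_{t\in P'}$ on $[s,u]$ with*

$$P'\supset P,\qquad y_u=x_u,\qquad \|y_t-x_t\|\le\delta\quad(t\in P).$$

Choose $\delta_t>0$, $t\in P$, with sum at most $\delta$. Put $\Delta_t=\sum_{b\in P,\,b>t}\delta_b$. We construct the new track downwards along $P$, keeping $\|y_t-x_t\|\le\Delta_t$.

Suppose it has been constructed on $[t,u]$, and let $(t',t]$ be the next interval of the old track. Since $U_t$ is regular, the set

$$\{V\in K_{t',t}:\|Vy_t-U_ty_t\|<\delta_t\}$$

is a neighbourhood of $U_t$. By Step 5 it contains some $V\in G_{t',t}(y_t,\varepsilon)$. Append an $\varepsilon$-track from $y_t$ to $y_{t'}:=Vy_t$. Then

$$\|y_{t'}-x_{t'}\|\le\delta_t+\|y_t-x_t\|\le\Delta_{t'}.$$

Now suppose that $t$ is a limit from the right of points of $P$. For $b\in P$ with $b>t$, consider

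$$\{y\in K_{t,b}y_b:\|y-x_t\|\le\Delta_t\}.$$

This set is nonempty: by (T1) we can write $x_t=Vx_b$ with $V\in K_{t,b}$, and then $Vy_b$ belongs to it. These sets are weakly compact and decrease as $b\downarrow t$. Choose $y_t$ in their intersection.

Every time $c>t$ already constructed exceeds some such $b$, so $y_t\in K_{t,b}y_b\subset K_{t,c}y_c$. Hence (T1) is preserved. Properties (T2) and (T3) are inherited from the appended tracks.

**Step 7. Exact trajectories.**

*For $s<u$ and $x\in H_u$, there are $z_r\in H_r$, $r\in[s,u]$, with*

$$z_u=x,\qquad z_a\in K_{a,b}z_b\quad(s\le a<b\le u). \tag{5}$$

By Steps 4 and 6, there are $2^{-k}$-tracks $(x_t^k)_{t\in P_k}$ starting from $x$ such that $P_k\subset P_{k+1}$ and $\|x_t^{k+1}-x_t^k\|\le2^{-k}$ on $P_k$.

For $r\in[s,u]$, let $r(k)=\min(P_k\cap[r,u])$. With $\mathbb B$ the closed unit ball of $H_r$, put

$$D_k(r)=K_{r,r(k)}\,x^k_{r(k)}+2^{1-k}\mathbb B.$$

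This set is weakly compact, hence norm closed. By (T3), $\kappa(D_k(r))\le3\cdot2^{-k}$. By (T1),

$$K_{r,r(k+1)}x^{k+1}_{r(k+1)}\subset K_{r,r(k)}x^{k+1}_{r(k)}\subset K_{r,r(k)}x^k_{r(k)}+2^{-k}\mathbb B,$$

so $D_{k+1}(r)\subset D_k(r)$. Consequently $D(r)=\bigcap_kD_k(r)$ is norm compact. Moreover, any sequence whose $k$-th term lies in $D_k(r)$ is totally bounded, so it has a subsequence converging in norm to a point of $D(r)$. Note that $D(u)=\{x\}$.

Fix a finite set $S\subset[s,u]$. For each $k$ we define vectors $z_r^k\in K_{r,r(k)}x^k_{r(k)}$, $r\in S$.

For $r\in S\cap P_k$, put $z_r^k=x_r^k$. Next, let $(t',t]$ be an interval of the $k$-th track, and let $b_1>\dots>b_m$ be the points of $S\cap(t',t)$. Put $b_0=t$ and $b_{m+1}=t'$. By Step 1 and the regularity in (T2), there are $V_j\in K_{b_j,b_{j-1}}$ with

$$\|V_{m+1}\cdots V_1x_t^k-x_{t'}^k\|\le2^{-k}.$$

Put $z_{b_j}^k=V_j\cdots V_1x_t^k$ for $1\le j\le m$. We claim that

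$$\operatorname{dist}(z_a^k,K_{a,b}z_b^k)\le2^{-k}\qquad(a<b\text{ in }S). \tag{6}$$

The distance is zero if $b\in P_k$, or if $a$ and $b$ lie in the same open interval $(t',t)$. Otherwise $a\le t'<b<t$ for some interval of the track. In that case $z_a^k\in K_{a,t'}x_{t'}^k$, and $x_{t'}^k$ is within $2^{-k}$ of $K_{t',b}z_b^k$. This proves (6).

The function $(y,z)\mapsto\operatorname{dist}(y,K_{a,b}z)$ is norm continuous. Passing to a subsequence, we obtain $z_r\in D(r)$, $r\in S$, satisfying $z_a\in K_{a,b}z_b$ for all $a<b$ in $S$.

Thus the closed conditions $z_a\in K_{a,b}z_b$ have the finite intersection property in $\prod_{r\in[s,u]}D(r)$. This product of norm-compact sets is compact by Tychonoff's theorem, and (5) follows.

**Step 8. Conclusion.**

Take $(z_r)$ as in (5). For $s\le a<b\le u$, replace $K_{a,b}$ by $\{V\in K_{a,b}:Vz_b=z_a\}$, and leave the other sets unchanged. This is a subsystem, so it equals $K$. In particular $K_{s,u}x=\{z_s\}$. Since $x$ was arbitrary, $K_{s,u}$ is a singleton. ∎

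## 3. Elementary estimates

Let $B_R$ be the closed ball of radius $R$ about the origin. Every Lévy-type operator satisfies $A1=0$ and the minimum principle:

$$g\in C_b^2,\quad g\ge0,\quad g(x)=0\qquad\Longrightarrow\qquad Ag(x)\ge0. \tag{7}$$

**Lemma 4.**

(a) If $F\in(C_c^\infty)^n$ and $\Phi:\mathbb R^n\to\mathbb R$ is smooth and convex, then $A(\Phi\circ F)\ge\nabla\Phi(F)\cdot AF$.

(b) For each $R$ there are a finite set $\mathcal E_R\subset C_c^\infty$ and a constant $C_R$, both independent of $A$, such that every smooth $f$ supported in $B_R$ satisfies

$$|Af|\le C_R\|f\|_{C^2}\sum_{\varphi\in\mathcal E_R}|A\varphi|.$$

*Proof.* For (a), apply (7) to $\Phi(F(\cdot))-\Phi(F(x))-\nabla\Phi(F(x))\cdot(F(\cdot)-F(x))$.

For (b), take $\chi\in C_c^\infty$ with $1_{B_R}\le\chi\le1$. Let $\mathcal E_R$ consist of the functions $\chi(z)$, $z_1\chi(z),\dots,z_d\chi(z)$ and $|z|^2\chi(z)$. Normalise $f$ so that $f$, its gradient and the operator norm of its Hessian are bounded by $1$.

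If $\chi(x)=0$, apply (7) to $\chi\pm f$ to get $|Af(x)|\le A\chi(x)$. Otherwise $x$ lies in a fixed bounded set. By Taylor's formula, (7) applies to

$$g_\pm(z)=\chi(z)\Big(|z-x|^2\pm\big[f(z)-f(x)-\nabla f(x)\cdot(z-x)\big]\Big).$$

Since $\chi f=f$, the function $g_\pm$ is $\pm f$ plus a linear combination of elements of $\mathcal E_R$ with bounded coefficients. The bound follows. ∎

Fix a radial, radially nonincreasing $\theta\in C_c^\infty$ with $1_{B_1}\le\theta\le1$. Put

$$\theta_n=\theta(\cdot/n),\qquad \bar p(x)=\sup_{|\xi|\le1}|p(x,\xi)|,\qquad \|f\|_*=\max_{0\le k\le2}\ \sup_x\,(1+|x|)^k|\nabla^kf(x)|.$$

**Lemma 5.** The following hold with constants independent of the symbol. They also hold for symbols that depend on $(t,x)$.

(a) For $r>0$,

$$|p(x,\xi)|\le2\big(1+|\xi|^2/r^2\big)\sup_{|\eta|\le r}|p(x,\eta)|.$$

Moreover, $|\ell(x)|+\operatorname{tr}Q(x)+\int(1\wedge|y|^2)N(x,dy)\le C\bar p(x)$.

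(b) If $m$ is a finite measure and $p(\cdot,\xi)\in L^1(m)$ for all $\xi$, then $\bar p\in L^1(m)$.

(c) $|Af(x)|\le C\|f\|_*\,q(x)$.

(d) $|A\theta_n|\le Cq$ for $n\ge1$. For $n>|x|$,

$$|A(\theta_ne_\xi)(x)-Ae_\xi(x)|\le\int\big(1-\theta_n(x+y)\big)N(x,dy)=|A\theta_n(x)|,$$

and the right side decreases to zero as $n\to\infty$.

*Proof.* We use the standard fact that $\xi\mapsto|p(x,\xi)|^{1/2}$ is even and subadditive.

(a) For the first bound, use $|p(x,\xi)|\le n^2|p(x,\xi/n)|$ with $n=\lceil|\xi|/r\rceil$. Averaging $\operatorname{Re}p(x,\cdot)$ over the unit ball bounds the terms in $Q$ and $N$. The term in $\ell$ is then bounded because

$$|\operatorname{Im}p(x,\xi)+\ell(x)\cdot\xi|\le\int(1\wedge|y|^2)N(x,dy)\qquad(|\xi|\le1).$$

(b) The function $w(\xi)=m(|p(\cdot,\xi)|)^{1/2}$ is finite, measurable, even and subadditive. Some set $\{w\le n\}$ has positive Lebesgue measure. By Steinhaus's theorem $w$ is bounded near zero, and hence on bounded sets.

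For $|\xi|\le1$, average the inequality $|p(x,\xi)|\le2|p(x,\eta)|+2|p(x,\xi-\eta)|$ over $\eta\in B_1$. This gives $\bar p(x)\le C\int_{B_2}|p(x,\eta)|\,d\eta$, which is $m$-integrable.

(c) Fix $x$. Put $\rho=(1+|x|)/2$ and $g(y)=f(x+\rho y)$. Then $Af(x)=\tilde Ag(0)$, where $\tilde A$ is the operator with Lévy exponent $\xi\mapsto p(x,\xi/\rho)$. By (a), its triplet is bounded by $Cq(x)$.

We have $|g|\le\|f\|_*$ everywhere. For $|y|\le1$ we have $1+|x+\rho y|\ge\rho$, so the first two derivatives of $g$ are bounded by $\|f\|_*$ on $B_1$. Taylor's formula gives the claim.

(d) The first bound follows from (c), since $\sup_n\|\theta_n\|_*<\infty$. For $n>|x|$, the functions $1-\theta_n$ and $(1-\theta_n)e_\xi$ vanish near $x$, so only the jump integral contributes. The convergence follows by dominated convergence. ∎

## 4. Proof of Theorem 2

Write $\|\cdot\|_r$ for the norm of $L^1(\mu_r)$. By (3) and Lemma 4(b), there are locally integrable functions $\gamma_R$ such that

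$$\|A_rf\|_r\le\gamma_R(r)\|f\|_{C^2}\qquad\text{for smooth }f\text{ supported in }B_R. \tag{8}$$

Let $\mathcal D$ be the space of smooth real functions $(r,x)\mapsto f_r(x)$ on $\mathbb R\times\mathbb R^d$ that vanish outside $\mathbb R\times B_R$ for some $R$. Put $Lf_r=\partial_rf_r+A_rf_r$. For $f\in\mathcal D$, equation (3) gives

$$\mu_b(f_b)-\mu_a(f_a)=\int_a^b\big[\mu_b(\partial_rf_r)+\mu_r(A_rf_a)\big]\,dr.$$

Sum this over a partition of $[s,t]$ and let the mesh tend to zero. By (8) and weak continuity,

$$\mu_t(f_t)-\mu_s(f_s)=\int_s^t\mu_r(Lf_r)\,dr. \tag{9}$$

**Step 1. A system of transition operators.**

Let $\Pi_{s,t}$ be the weakly compact convex set of couplings of $\mu_s$ and $\mu_t$. Disintegrate $\pi\in\Pi_{s,t}$ as $\mu_s(dx)\pi_x(dy)$, and put $T_\pi\varphi(x)=\pi_x(\varphi)$.

The operator $T_\pi$ is a contraction $L^j(\mu_t)\to L^j(\mu_s)$ for $j=1,2$. Since $C_b$ is dense in $L^2$, the map $\pi\mapsto T_\pi$ is continuous for the weak operator topology on the $L^2$ spaces. A composition of such operators over adjacent time intervals is again of this form.

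Put $c_{s,t}(f)=\int_s^t\|Lf_r\|_r\,dr$ and define

$$K_{s,t}=\big\{T_\pi:\ \pi\in\Pi_{s,t},\ \ \|T_\pi f_t-f_s\|_s\le c_{s,t}(f)\text{ for all }f\in\mathcal D\big\}. \tag{10}$$

The conditions in (10) are closed, so $K_{s,t}$ is compact. If $U\in K_{r,s}$ and $V\in K_{s,t}$, then

$$\|UVf_t-f_r\|_r\le\|Vf_t-f_s\|_s+\|Uf_s-f_r\|_r\le c_{r,t}(f).$$

Thus $K_{r,s}K_{s,t}\subset K_{r,t}$.

**Step 2. The sets $K_{s,t}$ are nonempty.**

We have $T_\pi\in K_{s,t}$ exactly when

$$J_{f,g}(\pi):=\int g(x)\big(f_s(x)-f_t(y)\big)\,\pi(dx,dy)-c_{s,t}(f)\le0$$

for all $f\in\mathcal D$ and all continuous $g:\mathbb R^d\to[-1,1]$. Each $J_{f,g}$ is continuous and affine.

Suppose that no such $\pi$ exists. By compactness, finitely many of the conditions, given by pairs $(f^i,g^i)$ with $i\le n$, are already incompatible. The image of $\Pi_{s,t}$ under $(J_{f^i,g^i})_i$ is then a compact convex set disjoint from $(-\infty,0]^n$. By separation there are $\lambda_i\ge0$ such that $\sum_i\lambda_iJ_{f^i,g^i}>0$ on $\Pi_{s,t}$.

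Absorb $\lambda_i$ into $f^i$. Put $F=(f^i)_i$, $G=(g^i)_i$ and $c=\sum_ic_{s,t}(f^i)$. Then

$$\max_{\pi\in\Pi_{s,t}}\int G(x)\cdot F_t(y)\,\pi(dx,dy)<\mu_s(G\cdot F_s)-c.$$

By Kantorovich duality for bounded continuous costs [24, Theorem 5.10], the maximum equals the infimum of $\mu_s(a)+\mu_t(b)$ over $a,b\in C_b$ with $a(x)+b(y)\ge G(x)\cdot F_t(y)$. Choose such $a,b$ with

$$\mu_s(a)+\mu_t(b)<\mu_s(G\cdot F_s)-c,$$

and define

$$\Phi(z)=\sup_x\big(G(x)\cdot z-a(x)\big),\qquad z\in\mathbb R^n.$$

This function is convex and $1$-Lipschitz in each coordinate. It satisfies $\Phi(F_t)\le b$ and $\Phi(F_s)\ge G\cdot F_s-a$. Hence

$$\mu_t(\Phi(F_t))-\mu_s(\Phi(F_s))<-c. \tag{11}$$

After mollifying, we may assume that $\Phi$ is smooth and convex, that $|\partial_i\Phi|\le1$, and that (11) still holds. Apply (9) to $\Phi(F)-\Phi(0)\in\mathcal D$. By Lemma 4(a), the left side of (11) is at least

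$$\int_s^t\mu_r\big(\nabla\Phi(F_r)\cdot LF_r\big)\,dr\ge-c.$$

This is a contradiction.

**Step 3. The Markov process.**

Apply Theorem 3 with $H_t=L^2(\mu_t)$. We obtain $T_{s,t}\in K_{s,t}$ with $T_{r,s}T_{s,t}=T_{r,t}$. The finite-dimensional laws built from the corresponding kernels satisfy

$$E\prod_{j=0}^m\varphi_j(X_{t_j})=\mu_{t_0}\Big(\varphi_0\,T_{t_0,t_1}\big(\varphi_1\,T_{t_1,t_2}(\cdots\varphi_m)\big)\Big),$$

so they are consistent. Kolmogorov's theorem gives a Markov process $X$ with marginals $\mu_t$ and transition operators $T_{s,t}$. Let $(\mathcal F_t)$ be its completed natural filtration.

For $f\in C_c^\infty$, viewed as constant in time, (10) gives

$$\begin{aligned}E\big(f(X_t)-f(X_s)\big)^2&=\mu_s\big(T_{s,t}(f^2)-f^2\big)-2\mu_s\big(f\,(T_{s,t}f-f)\big)\\&\le c_{s,t}(f^2)+2\|f\|_\infty c_{s,t}(f).\end{aligned}$$

Thus $X$ is continuous in probability in $\mathbb R^d\cup\{\infty\}$, and we may take it jointly measurable. Functions on $\mathbb R^d$ are extended by zero at $\infty$.

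**Step 4. The martingale property.**

Fix $f\in C_c^\infty$, times $s<t$ and an $\mathcal F_s$-measurable variable $Z$ with $|Z|\le1$. Given $\varepsilon>0$, choose $\varphi\in\mathcal D$ with

$$\int_s^t\|A_rf-\varphi_r\|_r\,dr<\varepsilon.$$

For $[a,b]\subset[s,t]$, apply (10) to the test function $g_r=f+\int_r^b\varphi_v\,dv$. It satisfies

$$Lg_r=A_rf-\varphi_r+A_r\int_r^b\varphi_v\,dv.$$

By (8), with $C$ and $R$ depending only on $\varphi$ and $[s,t]$,

$$\Big\|T_{a,b}f-f-\int_a^b\varphi_v\,dv\Big\|_a\le\int_a^b\|A_rf-\varphi_r\|_r\,dr+C(b-a)\int_a^b\gamma_R(r)\,dr.$$

By the Markov property at time $a$, the right side also bounds

$$\Big|E\Big[Z\Big(f(X_b)-f(X_a)-\int_a^b\varphi_v(X_a)\,dv\Big)\Big]\Big|.$$

Sum over a partition of $[s,t]$ and let the mesh tend to zero. By continuity in probability, the sums of the terms $\int_a^b\varphi_v(X_a)\,dv$ converge in $L^1$ to $\int_s^t\varphi_v(X_v)\,dv$. This integral is within $\varepsilon$ of $\int_s^tA_vf(X_v)\,dv$ in $L^1$. Hence

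$$|E[Z(M_t^f-M_s^f)]|\le2\varepsilon.$$

The same approximation shows that $M^f$ is adapted. Since $\varepsilon$ was arbitrary, $M^f$ is a martingale.

Apply martingale regularisation to a countable set of test functions that is dense in $C_0$. As in [10, Theorem 4.3.6], this gives a modification of $X$ that is càdlàg in $\mathbb R^d\cup\{\infty\}$. A modification has the same finite-dimensional laws, and by Fubini's theorem the same time integrals. This proves the first assertion of the theorem.

**Step 5. Non-explosion and characteristics.**

Assume (4). The process

$$Y_t=1-\chi_n(X_t)+\int_0^t|A_r\chi_n|(X_r)\,dr$$

is a nonnegative càdlàg submartingale. By Doob's inequality,

$$P\big(X_t\notin\operatorname{supp}\chi_n\text{ for some }t\le T\big)\le EY_T=\mu_T(1-\chi_n)+\int_0^T\|A_r\chi_n\|_r\,dr\longrightarrow0.$$

So the paths are almost surely bounded on bounded time intervals, and hence càdlàg in $\mathbb R^d$.

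By Lemma 5(d) and (3),

$$A_r(\theta_ne_\xi)\longrightarrow-p_r(\cdot,\xi)e_\xi\quad\text{in }L^1\big([0,T]\times B_R,\ \mu_r(dx)\,dr\big).$$

Lemma 5(a) and (b) then show that $|\ell_r|+\operatorname{tr}Q_r+\int(1\wedge|y|^2)N_r(\cdot,dy)$ is integrable on these sets. Its integral along the path is therefore almost surely finite on bounded time intervals.

Stop the martingale $M^{\theta_ne_\xi}$ when $X$ first leaves $B_R$, and let $n\to\infty$. It follows that

$$e_\xi(X_t)-e_\xi(X_0)+\int_0^te_\xi(X_r)\,p_r(X_r,\xi)\,dr \tag{12}$$

is a local martingale for every $\xi$, in the usual augmentation of the filtration. By [12, Theorem II.2.42], this is equivalent to $X$ being a semimartingale with the stated characteristics. ∎

## 5. Proof of Theorem 1

**Part (a).** For a process with symbol $p$, the process (12) is a local martingale. Its supremum over $[0,t]$ is at most $2+\int_0^t|p(X_r,\xi)|\,dr$, which has expectation $2+t\mu(|p(\cdot,\xi)|)<\infty$. It is therefore a martingale. Taking expectations gives (1).

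**Part (c).** Assume $\mu(q)<\infty$. By Lemma 5(c), $Af\in L^1(\mu)$ for every Schwartz function $f\in\mathcal S$.

Suppose that (ii) holds. Then $\mu_t\equiv\mu$ satisfies (3). By Lemma 5(d) and dominated convergence, (4) holds with $\chi_n=\theta_n$. Theorem 2 gives (iv).

To obtain periodic kernels, note that the sets (10) now depend only on $t-s$. Apply Theorem 3 on $[0,h]$ and repeat the selection on each interval $[jh,(j+1)h]$. Define the remaining $T_{s,t}$ by multiplying across the grid points. These operators lie in $K_{s,t}$ and satisfy the Chapman–Kolmogorov equation, so Steps 3–5 of Section 4 apply to them.

Clearly (iv) implies (iii). If (iii) holds, the argument of part (a), applied to the local martingale $M^f$, gives

$$\mu(Af)=0\qquad\text{for all }f\in\mathcal S. \tag{13}$$

This implies (ii). Thus (ii), (iii), (iv) and (13) are equivalent.

Let $S_R(\xi)$ be the integral in (2). By Lemma 5(a),

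$$\int_{B_R}|p(x,\xi)|\,\mu(dx)\le C_R(1+|\xi|^2)\,\mu(q).$$

Write $f\in\mathcal S$ as $f=\int e_\xi\hat f(\xi)\,d\xi$. Then $Af=-\int e_\xi\,p(\cdot,\xi)\hat f(\xi)\,d\xi$. Fubini's theorem gives

$$\int S_R(\xi)\hat f(\xi)\,d\xi=-\int_{B_R}Af\,d\mu\longrightarrow-\mu(Af)\qquad(R\to\infty).$$

So (2) is equivalent to (13).

**Part (b).** By Lemma 5(b), $\mu(q)\le\mu(\bar p)<\infty$, so part (c) applies. We also have $|p(x,\xi)|\le2(1+|\xi|^2)\bar p(x)$. By dominated convergence, the left side of (1) is a continuous function of $\xi$, and it is the limit of $S_R$ in $\mathcal S'$. Hence (2) is equivalent to (i). ∎

## 6. Consequences and sharpness

For a given Itô process, uniqueness is needed only among Markov solutions, and only for the one initial law $\mu$.

**Corollary 6.** Let $X$ be an Itô process with symbol $p$, and let $\mu(q)<\infty$. Suppose that all Markov processes with symbol $p$ and initial law $\mu$ have the same one-dimensional marginals. Then $\mu$ is invariant for $X$ if and only if (2) holds. If all the integrals in (1) exist, this is equivalent to (1) for all $\xi$.

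*Proof.* Necessity is part of Theorem 1. For sufficiency, compare $X$ started from $\mu$ with the process in Theorem 1(iv). ∎

For example, consider $dX=\Phi(X_-)\,dZ$, where $Z$ is any Lévy process, with exponent $\psi$, and $\Phi$ is locally Lipschitz with linear growth. The symbol is $\psi(\Phi(x)^\top\xi)$, so $q$ is bounded. Solutions of the martingale problem are weak solutions of the SDE [15], and these are unique in law.

Thus (2) characterises the invariant laws among all probability measures, with no moment condition on $Z$ or $\mu$. This covers the SDEs treated in [4]. It includes the heavy-tailed Ornstein–Uhlenbeck processes for which the integral in (1) does not exist.

The next example shows that the uniqueness hypothesis in Corollary 6 cannot be dropped, and that Theorem 1(iv) fails for Itô processes.

**Example 7.** Let $d=1$. Put $\sigma=1$ on $[0,\infty)$ and $\sigma=-1$ on $(-\infty,0)$. Let

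$$p(x,\xi)=-i\sigma(x)\xi+1-e^{-ix\xi},\qquad \mu(dx)=\tfrac12e^{-|x|}\,dx.$$

The characteristics are bounded, and $Af=\sigma f'+f(0)-f$. The criterion holds, because

$$\int e^{ix\xi}p(x,\xi)\,\mu(dx)=\frac{\xi^2}{1+\xi^2}+\frac1{1+\xi^2}-1=0.$$

A process with this symbol jumps only to $0$. Between jumps it is absolutely continuous, with $\dot X=\sigma(X)$ almost everywhere. Since $\dot X=0$ almost everywhere on $\{t:X_t=0\}$, that set is null. Hence $|X|$ grows at unit speed between jumps, and jumps occur at rate one. The only freedom is the sign chosen on leaving $0$. Always choosing the positive sign gives an Itô process.

For any Itô process with this symbol, Blumenthal's zero–one law makes the sign deterministic under $P^0$. By the strong Markov property, the same sign is chosen after every jump. One of the two open half-lines therefore has mass at most $e^{-t}$ at time $t$.

So $\mu$ is invariant for no Itô process with symbol $p$. A process as in Theorem 1(iv) is obtained by tossing a fair coin after each jump.

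Finally, Theorem 3 extends Kellerer's one-dimensional theorem [13]. The extension to higher dimensions is listed as open in [8].

**Corollary 8.** Let $I$ be an interval, and let $(\mu_t)_{t\in I}$ be probability measures on $\mathbb R^d$ with finite first moments, increasing in convex order. Then there is a Markov martingale with marginals $\mu_t$.

*Proof.* Let $K_{s,t}$ consist of the operators $T_\pi$, where $\pi\in\Pi_{s,t}$ satisfies

$$\int g(x)(y-x)\,\pi(dx,dy)=0\qquad\text{for all }g\in C_b.$$

Strassen's theorem [22] says that such a coupling exists whenever $\mu_s\le\mu_t$ in convex order. The conditions are closed, because the fixed marginals make $|x|+|y|$ uniformly integrable. They are preserved under composition, by the tower property. Apply Theorem 3 and Kolmogorov's theorem. ∎

This does not conflict with the counterexamples of Pammer, Robinson and Schachermayer [18], who work with filtrations satisfying the usual conditions. As Example 7 illustrates, requiring the Markov property for a right-continuous filtration is a real additional restriction.
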